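\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand\R{{\mathbb R}}
\newcommand\Reg{\mathcal R}
\newcommand\cD{\mathcal D}
\newcommand\cE{\mathcal E}
\newcommand\cG{\mathcal G}
\newcommand\cH{\mathcal H}
\newcommand\cI{\mathcal I}
\newcommand\cK{\mathcal K}
\newcommand\cL{\mathcal L}
\newcommand\cM{\mathcal M}
\newcommand\cP{\mathcal P}
\newcommand\cQ{\mathcal Q}
\newcommand\jx{\langle x\rangle}
\DeclareMathOperator{\dv}{div}
\newcommand\Step[1]{\par\medskip\noindent {\sc Step~#1.}\quad}

\begin{document}

\title[Gevrey threshold for modified scattering]{The Gevrey threshold for modified scattering in the focusing long-range nonlinear Schr\"odinger equation}
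\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 35Q55; secondary 35B40, 35B35}
\keywords{Nonlinear Schr\"odinger equation; long-range scattering; Gevrey classes; modulational instability}

\begin{abstract}
We study the large-time behavior of the solutions of
\[
i\partial_t u+\Delta u=\lambda|u|^\alpha u
\]
in $\R^N$, $N\ge1$, for real $\lambda$ and $0<\alpha<\frac2N$. Let $s_*=\frac{4-N\alpha}{4-2N\alpha}$. For an open set of large, nonvanishing, oscillating initial values of Gevrey order $s\le s_*$, we prove that the solution decays at the linear rate, and we give its asymptotic profile and phase. In the focusing case the exponent $s_*$ is optimal: in a Gevrey class of order $s>s_*$, the initial values for which such a description holds with two derivatives form a meager set.
\end{abstract}

\maketitle

\section{Introduction}

This paper deals with the Cauchy problem
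\begin{equation}\tag{NLS}\label{NLS}
\begin{cases}
i\partial_t u+\Delta u=\lambda|u|^\alpha u,\\
u(0,x)=u_0,
\end{cases}
\end{equation}
on $\R^N$, $N\ge1$, where $\lambda\in\R$ and
\begin{equation}\label{gam}
\gamma:=\frac{N\alpha}2\in(0,1).
\end{equation}
Our main concern is the focusing case $\lambda<0$. Every $u_0\in L^2(\R^N)$ produces a global solution~\cite{Ts}, and the question is how it behaves as $t\to\infty$.

When $\alpha\le\frac2N$, the nonlinearity has long range and one cannot expect solutions to be asymptotically free~\cite{St,Ba}. At the critical power $\alpha=\frac2N$, the free behavior must be corrected by a logarithmic phase. This is known as modified scattering. See~\cite{Oz,SW2} for the final state problem, \cite{HN} for small initial values in dimension $N\le3$, and \cite{CN2} for large, nonvanishing, oscillating initial values in any dimension. These results cover both signs of $\lambda$, and they use only finitely many derivatives and moments of the data. Cazenave, Han and Naumkin~\cite{CHN} carried the method of~\cite{CN1,CN2} down to $\frac2{N+2}<\alpha<\frac2N$, again with finitely many derivatives, but under the dissipative assumption $\Im\lambda<0$.

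For real $\lambda$ and $\alpha<\frac2N$, much less is known. Hayashi, Kaikina and Naumkin~\cite{HKaN} treated small, analytic, nonvanishing initial values in dimension one. Their phase is explicit if $\alpha>1$. According to the accounts in~\cite{KM,SW1}, Han~\cite{Han} extended this result to a class of large initial values in dimension $N\ge2$, with an asymptotic formula for $\alpha>4/(N+\sqrt{N^2+8N})$. Recently, Shen and Wu~\cite{SW1} solved the final state problem in the whole range~\eqref{gam} for small, analytic, nonvanishing final states. Kawamoto and Mizutani~\cite{KM} removed analyticity from the final state problem when $N=1$ and $\frac4{\sqrt7}<\alpha<2$, using an energy which is positive because $\lambda>0$. Gevrey classes have been used for related equations with a smooth cubic nonlinearity~\cite{HKtN,GV1}. These works leave open whether analyticity is needed for the focusing equation~\eqref{NLS}, and if it is not, how much regularity is.

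We answer this question for the Cauchy problem, for all $N$ and all $\alpha$ satisfying~\eqref{gam}. The dividing line is the Gevrey class of order
\begin{equation}\label{sstar}
s_*=\frac{2-\gamma}{2-2\gamma}=\frac{4-N\alpha}{4-2N\alpha}>1 .
\end{equation}
To state the results we need some notation. We fix an integer $n>\frac N\alpha+1$ and set
\[
\omega(x)=\jx^{-n},\qquad \jx=(1+|x|^2)^{\frac12}.
\]
Thus $n\alpha>N$ and $\jx\omega\in L^2(\R^N)$. For $s\ge1$ and $r>0$, we let $G^s_r$ be the Banach algebra of functions $f$ such that
\[
\|f\|_{s,r}=\sum_{j\ge0}\frac{r^j}{(j!)^s}\max_{|\beta|=j}\|D^\beta f\|_{H^N}<\infty .
\]
Given $b>0$, the pseudo-conformal transformation
\begin{equation}\label{PC}
u(t,x)=(1+bt)^{-\frac N2}e^{i\frac{b|x|^2}{4(1+bt)}}\,v\Bigl(\frac t{1+bt},\frac x{1+bt}\Bigr)
\end{equation}
turns~\eqref{NLS}, with $u_0=e^{ib|x|^2/4}v_0$, into
\begin{equation}\tag{NLS$_b$}\label{NLSb}
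\begin{cases}
i\partial_t v+\Delta v=\lambda\mu(t)^2|v|^\alpha v,\qquad 0\le t<\frac1b,\\
v(0,x)=v_0 .
\end{cases}
\end{equation}
Here and throughout,
\[
\tau=\tau(t)=1-bt,\qquad \mu(t)=\tau^{-1+\frac\gamma2}.
\]
Our first result is the following.

\begin{thm}\label{T1}
Assume~\eqref{gam}, and let $\lambda\in\R$, $1\le s\le s_*$ and $r,K>0$. There exists $b_0$ with the following property. Let $b\ge b_0$, let $\|z\|_{s,r}\le K$, and let $u$ be the solution of~\eqref{NLS} with $u_0=e^{ib|x|^2/4}\omega e^{z}$. Then, with $y=\frac x{1+bt}$,
\begin{equation}\label{asy}
u(t,x)=(1+bt)^{-\frac N2}\,W(y)\exp\Bigl(i\frac{b|x|^2}{4(1+bt)}+i\Theta(t,y)+\varepsilon(t,y)\Bigr),
\end{equation}
where $W=\omega e^{z_\infty}$ and
\[
\Theta(t,y)=\sum_{1\le j\le 1/\gamma}\phi_j(y)\int_1^{1+bt}\varsigma^{-j\gamma}\,d\varsigma .
\]
The functions $z_\infty$ and $\phi_j$ belong to $W^{l,\infty}(\R^N)$ for every $l$. The $\phi_j$ are real and are determined by $|W|$, and $\phi_1=-\frac\lambda b|W|^\alpha$. There is $\delta>0$ such that
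\[
\|\varepsilon(t)\|_{W^{l,\infty}}\le C_l(1+bt)^{-\delta}\qquad\text{for all } t\ge0,\ l\ge0.
\]
In particular, $(bt)^{\frac N2}\|u(t)\|_{L^\infty}\to\|W\|_{L^\infty}$ as $t\to\infty$.
\end{thm}

For the converse, we keep only a small part of this conclusion. Given $b>0$ and an integer $k\ge2$, let $\Reg_k$ be the set of $v_0\in L^2(\R^N)$ such that, whenever $0<\tau\le\frac1k$, the solution $v(t)$ of~\eqref{NLSb} is of class $C^1$, does not vanish, and satisfies
\begin{equation}\label{reg}
|v|\le k\omega,\quad |v(t,0)|\ge\frac1k,\quad
\Bigl\|\Re\frac{\nabla v}v\Bigr\|_{W^{1,\infty}}\le k,\quad
\Bigl\|\Im\frac{\nabla v}v\Bigr\|_{W^{1,\infty}}\le k\tau^{-1+\frac1k}.
\end{equation}
The sets $\Reg_k$ increase with $k$, and we let $\Reg=\bigcup_k\Reg_k$.

The initial values of Theorem~\ref{T1} belong to $\Reg$. More generally, $v_0\in\Reg$ as soon as~\eqref{asy} holds for large $t$ with
\begin{itemize}
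\item some nonvanishing $W$ such that $|W|\le C\omega$ and $\nabla W/W\in W^{1,\infty}$;
\item some real phase $\Theta$ such that $\|\nabla\Theta(t)\|_{W^{1,\infty}}=O(t^\kappa)$, $\kappa<1$;
\item some $\varepsilon(t)$ that is bounded in $W^{2,\infty}$.
\end{itemize}

\begin{thm}\label{T2}
Assume~\eqref{gam}, and let $\lambda<0$ and $s>s_*$. For all $b>0$, $r>0$, $n'\ge0$ and $v_*\in L^2(\R^N)$, the set
\[
\{h\in G^s_r;\ v_*+\jx^{-n'}h\in\Reg\}
\]
is meager in $G^s_r$.
\end{thm}

If $h$ is small in $G^s_r$, then so is $\log(1+h)$. Hence the two theorems combine as follows.

\begin{cor}\label{C1}
Assume~\eqref{gam}, let $\lambda<0$, $s\ge1$, $r>0$, and let $b$ be sufficiently large. The set $\{h\in G^s_r;\ \omega(1+h)\in\Reg\}$ is a neighborhood of $0$ if $s\le s_*$, and it is meager if $s>s_*$.
\end{cor}

\begin{rem}
We make a few comments on these statements.
\begin{enumerate}[{\rm (i)}]
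\item Theorem~\ref{T1} includes the endpoint $s=s_*$, and it puts no bound on the size of $u_0$. Since $s_*>1$, the function $z$ may have compact support, so analyticity is not needed.
\item As $\alpha$ goes from $0$ to $\frac2N$, the exponent $s_*$ increases from $1$ to $\infty$. This agrees with the fact that finitely many derivatives suffice at the critical power~\cite{CN2}.
\item If $\alpha>\frac1N$, then $\Theta$ has only one term, which is the phase of~\cite{HKaN}. For smaller $\alpha$, it is a finite expansion of the kind used in~\cite{SW1} for the final state problem.
\item Theorem~\ref{T2} applies to $v_*=\omega e^z$. So when $\lambda<0$, each solution of Theorem~\ref{T1} loses the behavior~\eqref{asy} under arbitrarily small perturbations of any Gevrey order $s>s_*$. These perturbations may decay like any prescribed power of $|x|$. Only large times enter~\eqref{reg}, so the loss is permanent.
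\item As in~\cite{CN2,CHN}, Theorem~\ref{T1} is limited to nonvanishing initial values with a strong quadratic phase. Theorem~\ref{T2} does not say what the generic solution does, and it does not exclude asymptotic formulas in a weaker norm such as $L^2$.
\end{enumerate}
\end{rem}

The value of $s_*$ is suggested by the modulational instability~\cite{BF}. Linearize~\eqref{NLSb}, with $\lambda<0$, around a solution that does not depend on $x$. A mode of frequency $\xi$ oscillates while $\mu(t)\lesssim|\xi|$, and afterwards it grows at a rate of order $\mu|\xi|$. Now
\begin{equation}\label{int}
\int_0^{1/b}\mu(t)\,\mathbf 1_{\{\mu(t)\ge y\}}\,dt=\frac2{b\gamma}\,y^{\frac1{s_*}-1},\qquad y\ge1,
\end{equation}
so the total amplification is about $\exp(c|\xi|^{1/s_*})$.

The proof of Theorem~\ref{T1} rests on the main idea of~\cite{CHN}, which is to let the derivatives of order $j$ grow in time at a rate that increases with $j$. Low orders are estimated with a loss of derivatives. The highest orders are estimated without loss but with a singular coefficient, and their large growth rate absorbs that coefficient. In~\cite{CHN}, dissipation brings the coefficient down to the size $\tau^{-1}$, so the two regimes can be separated at a fixed order. Here the coefficient is $\mu^2\gg\tau^{-1}$. We therefore use all orders, and we separate the regimes at the moving order $j\approx\mu(t)^{1/s_*}$. By~\eqref{int}, the total growth allowed at order $j$ is then only $C^j$.

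To implement this, we split $v$ into a complex amplitude and a real phase, as in~\cite{Gr,GV1}, and we keep only the frequencies $|\xi|\lesssim\mu(t)$ in the phase. Time-dependent frequency cutoffs of this type appear in~\cite{GV2}. The spatial weights are those of~\cite{CN1}.

For Theorem~\ref{T2}, following an unstable mode through the nonlinear equation is difficult, because errors grow faster than the mode. We use duality instead. Suppose $\Reg_k$ contains a ball. A certain Fourier coefficient of $\log v(T)$ is then polynomially bounded on this ball, so by Ekeland's principle~\cite{Ek} its derivative is polynomially bounded at some point. We show that this derivative is exponentially large at every point. It is represented by a backward solution of the linearized equation. That solution grows by logarithmic convexity~\cite{AN}, applied to the Lagrangian displacement as in~\cite{LMP}. Two almost monotone energies then show that it stays large down to the initial time, and that its frequency stays essentially below $\mu(T)$.

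Section~\ref{sP} collects linear estimates and the properties of our norms. Section~\ref{sA} contains the a priori estimates for~\eqref{NLSb}, and Theorem~\ref{T1} is proved in Section~\ref{sG}. We study the linearized equation in Section~\ref{sL} and prove Theorem~\ref{T2} in Section~\ref{sT}.

\section{Preliminary estimates}\label{sP}

We write $\|\cdot\|$ for the $L^2$ norm. We fix a real, even function $\chi\in C_c^\infty(\R^N)$ with $0\le\chi\le1$, equal to $1$ on $\{|\xi|\le1\}$ and supported in $\{|\xi|\le2\}$.

We first record the $L^2$ theory of~\eqref{NLSb} and of its linearization at $v$,
\begin{equation}\label{LIN}
i\partial_tw+\Delta w=\lambda\mu^2\bigl(|v|^\alpha w+\alpha|v|^{\alpha-2}v\,\Re(\overline vw)\bigr).
\end{equation}
Solutions are taken in $C([0,T],L^2)\cap L^{p_0}((0,T),L^{\alpha+2})$, with $p_0=\frac{4(\alpha+2)}{N\alpha}$ and $T<\frac1b$.

\begin{prop}\label{pL2}
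Both equations are uniquely solvable from an $L^2$ value given at any time in $[0,T]$, and $\|v(t)\|$ is constant. The map $v_0\mapsto v(t)$ is differentiable on $L^2$, with derivative $w(0)\mapsto w(t)$. If $w_1,w_2$ solve~\eqref{LIN}, then $\Im\int\overline{w_1}w_2$ is constant.

Moreover, let $w,\widetilde w$ solve the equations linearized at $v,\widetilde v$, and let $\alpha_1=\min\{\alpha,1\}$. For all $t,t'\in[0,T]$,
\begin{gather}
\|w(t)\|\le C\|w(t')\|,\label{L2a}\\
\|w(t)-\widetilde w(t)\|\le C\|w(t')-\widetilde w(t')\|+C\|v(t')-\widetilde v(t')\|^{\alpha_1}\|w(t')\| ,\label{L2b}
\end{gather}
where $C$ depends on $v,\widetilde v$ only through a bound on their $L^2$ norms.
\end{prop}

\begin{proof}
Since $\mu$ is bounded on $[0,T]$, the argument of~\cite{Ts} (see also~\cite[Section~4.6]{Ca}) gives existence, conservation of mass, and Lipschitz dependence in the Strichartz norm on bounded sets of $L^2$. The real differential $F'$ of $F(z)=|z|^\alpha z$ satisfies
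\[
|F'(z)|\le C|z|^\alpha,\qquad |F'(z)-F'(z')|\le C|z-z'|^{\alpha_1}(|z|+|z'|)^{\alpha-\alpha_1}.
\]
On an interval $I$, H\"older's inequality gives
\[
\||f_1|^\alpha f_2\|_{L^{p_0'}L^{(\alpha+2)'}}\le|I|^{1-\frac{N\alpha}4}\|f_1\|_{L^{p_0}L^{\alpha+2}}^\alpha\|f_2\|_{L^{p_0}L^{\alpha+2}} .
\]
Strichartz's estimates on finitely many short intervals now yield the solvability of~\eqref{LIN} and the bounds~\eqref{L2a}--\eqref{L2b}. The difference $\widetilde v-v$ solves~\eqref{LIN} with $F'(v)$ replaced by $\int_0^1F'(v+\varsigma(\widetilde v-v))\,d\varsigma$, so the same estimate proves differentiability. Finally, $\Im\int\overline{w_1}w_2$ is constant because $F'(z)$ is symmetric on $\mathbb C=\R^2$.
\end{proof}

Next we introduce the spaces used for Theorem~\ref{T1}. Let $J=2n+N+2$ and $n_p=\min\{n,J-p\}$. We define the Hilbert space $Z$ by
\[
\|f\|_Z^2=\sum_{|\beta|\le J}\|\jx^{n_{|\beta|}}D^\beta(\omega f)\|^2\approx\sum_{|\beta|\le J}\|\jx^{n_{|\beta|}-n}D^\beta f\|^2 .
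\]
The equivalence holds because $n_p$ is nonincreasing and $|D^\beta\omega^{\pm1}|\le C_\beta\,\omega^{\pm1}$. Thus $H^J\subset Z\subset H^{n+N+2}$, and
\begin{equation}\label{sob}
\|D^\beta f\|_{L^\infty}\le C\|f\|_Z\qquad\text{for }|\beta|\le\tfrac{J+1}2 .
\end{equation}
Let $Y=W^{J,\infty}+Z$. We apply Leibniz's formula and, for a product of two elements of $Z$, use~\eqref{sob} on the factor with fewer derivatives. This gives
\begin{equation}\label{alg}
\|fg\|_Z\le C\|f\|_Y\|g\|_Z,\qquad \|fg\|_Y\le C\|f\|_Y\|g\|_Y .
\end{equation}

\begin{lem}\label{lE}
Let $V\in C([0,T],Z)$ be a real vector field whose space derivatives of all orders are bounded. If $A,f\in C([0,T],Z)$ satisfy
\[
\partial_tA=i\omega^{-1}\Delta(\omega A)-2V\cdot\nabla A+f,
\]
then for $0\le t'\le t\le T$,
\[
\|A(t)\|_Z\le\|A(t')\|_Z+\int_{t'}^t\bigl(C(1+\|V\|_Z)\|A\|_Z+\|f\|_Z\bigr).
\]
\end{lem}

\begin{proof}
The function $\psi=\omega A$ solves
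\[
\partial_t\psi=i\Delta\psi-2V\cdot\nabla\psi+2\omega^{-1}(V\cdot\nabla\omega)\psi+\omega f .
\]
By Friedrichs' mollifier lemma we may assume that $\psi$ is smooth. Let $|\beta|=p\le J$. We apply $D^\beta$, multiply by $\jx^{2n_p}D^\beta\overline\psi$, integrate, and take real parts.

The Laplacian contributes nothing if $p=J$. If $p<J$, it contributes at most $C\|\jx^{n_p-1}\nabla D^\beta\psi\|\,\|\jx^{n_p}D^\beta\psi\|$, and $n_p-1\le n_{p+1}$. After an integration by parts, the term $V\cdot\nabla D^\beta\psi$ contributes at most $C\|V\|_{W^{1,\infty}}\|A\|_Z^2$. The other terms of $D^\beta(V\cdot\nabla\psi)$ have the form $D^{\beta_1}V\,D^{\beta_2}\psi$ with $|\beta_1|,|\beta_2|\le p$ and $|\beta_1|+|\beta_2|=p+1$. By~\eqref{sob}, either $|D^{\beta_1}V|\le C\|V\|_Z$ or $|D^{\beta_2}\psi|\le C\omega\|A\|_Z$. So they contribute at most $C\|V\|_Z\|A\|_Z^2$. The term of order zero is estimated by~\eqref{alg}.
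\end{proof}

We now choose the growth allowed to each derivative. Until the end of Section~\ref{sG} we let $s=s_*$. Given $r>0$, $L\ge1$ and $b\ge6L/\gamma$, we set, for $i\ge1$ and $j\ge0$,
\begin{gather*}
\kappa_i(t)=\frac{2i^s}r\exp\Bigl(L\int_0^t\mu\,\bigl(1+i^{s-1}\mathbf 1_{\{\mu\ge i^s\}}\bigr)\,dt'\Bigr),\qquad
\theta_j(t)=\frac1{\kappa_1\cdots\kappa_j},\\
d_j(t)=\mu\,\bigl(j+\min\{\mu,(j+1)^s\}\bigr).
\end{gather*}
In particular $\theta_0=1$ and $d_0=\mu$.

\begin{lem}\label{lW}
Let $c_0=(s2^s)^{-1}$. For $0\le t<\frac1b$,
\begin{align}
&2i^s\le r\kappa_i\le4i^s, &&i\ge1,\label{w1}\\
&-\partial_t\theta_j\ge c_0L\,d_j\theta_j, &&j\ge1,\label{w2}\\
&\tbinom jl\theta_j\le\theta_l\theta_{j-l}, &&0\le l\le j,\label{w3}\\
&\tbinom jl\theta_j\le\tfrac4r(j-l+1)\,\theta_l\theta_{j-l+1}, &&1\le l\le j.\label{w4}
\end{align}
\end{lem}

\begin{proof}
By~\eqref{int}, $\int_0^{1/b}\mu\mathbf 1_{\{\mu\ge i^s\}}=\frac2{b\gamma}i^{1-s}$. So the exponent in $\kappa_i$ is at most $\frac{4L}{b\gamma}<\log2$, which proves~\eqref{w1}.

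Let $p=\min\{j,\lfloor\mu^{1/s}\rfloor\}$, so that $2p\ge\min\{j+1,\mu^{1/s}\}$. Then
\[
-\frac{\partial_t\theta_j}{\theta_j}=L\mu\Bigl(j+\sum_{i\le p}i^{s-1}\Bigr)\ge L\mu\Bigl(j+\frac{p^s}s\Bigr),
\]
which proves~\eqref{w2}.

Using~\eqref{int} again,
\begin{align*}
\log\frac{\kappa_{i+1}}{i+1}-\log\frac{\kappa_i}i
&\ge(s-1)\log\Bigl(1+\frac1i\Bigr)-Li^{s-1}\int_0^{1/b}\mu\,\mathbf 1_{\{i^s\le\mu<(i+1)^s\}}\\
&=(s-1)\log\Bigl(1+\frac1i\Bigr)-\frac{2L}{b\gamma}\Bigl(1-\Bigl(1+\frac1i\Bigr)^{1-s}\Bigr)\ge0 .
\end{align*}
Hence $M_j=j!\,\theta_j=\prod_{i\le j}(i/\kappa_i)$ is a product of nonincreasing factors. It follows that $M_j\le M_lM_{j-l}$, and that $M_jM_1\le M_lM_{j-l+1}$ for $1\le l\le j$. Since $1/M_1=\kappa_1\le\frac4r$, we obtain~\eqref{w3} and~\eqref{w4}.
\end{proof}

Given $T<\frac1b$, we fix an integer $m$ with
\begin{equation}\label{m}
m^s\ge\mu(T).
\end{equation}
For $X=Y$ or $X=Z$ and $0\le t\le T$, we set $|f|_{j,X}=\max_{|\beta|=j}\|D^\beta f\|_X$ and
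\[
\|f\|_{X,t}=\sum_{j=0}^m\theta_j(t)|f|_{j,X},\qquad [f]_{X,t}=\sum_{j=0}^md_j(t)\theta_j(t)|f|_{j,X}.
\]
We let $Z^m=\{f;\ D^\beta f\in Z\text{ for }|\beta|\le m\}$ and $\Pi=\Pi(t)=\chi(D/\mu(t))$.

\begin{lem}\label{lN}
There is a constant $C$, independent of $L,b,T,m$, such that for $0\le t\le T$,
\begin{gather}
\|fg\|_{X,t}\le C\|f\|_{Y,t}\|g\|_{X,t},\qquad
[fg]_{X,t}\le C\bigl([f]_{Y,t}\|g\|_{X,t}+\|f\|_{Y,t}[g]_{X,t}\bigr),\label{n1}\\
\sum_{j=0}^m\theta_j\max_{|\beta|=j}\|D^\beta(f\cdot\nabla g)-f\cdot\nabla D^\beta g\|_Z\le\frac C\mu\|f\|_{Y,t}[g]_{Z,t},\label{n2}\\
\mu^2\|(1-\Pi)f\|_{Z,t}+\mu\|\nabla\Pi f\|_{Z,t}\le C[f]_{Z,t}.\label{n3}
\end{gather}
Estimate~\eqref{n3} also holds with $\Pi$ replaced by $\chi(D/2\mu)$.
\end{lem}

\begin{proof}
By Leibniz's formula and~\eqref{alg}, $|fg|_{j,X}\le C\sum_l\binom jl|f|_{l,Y}|g|_{j-l,X}$. So~\eqref{n1} follows from~\eqref{w3} and from $d_j\le2^s(d_l+d_{j-l})$.

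The $j$-th term of~\eqref{n2} is at most $C\theta_j\sum_{l=1}^j\binom jl|f|_{l,Y}|g|_{j-l+1,Z}$. So~\eqref{n2} follows from~\eqref{w4} and from $i\le d_i/\mu$.

The operator $\Pi$ is the convolution with $\mu^N\varphi(\mu\,\cdot)$, where $\varphi$ is a Schwartz function of integral $1$. Since $\|f(\cdot-y)\|_Z\le C\langle y\rangle^n\|f\|_Z$ and $\mu\ge1$, we get
\[
\mu^2|(1-\Pi)f|_{j,Z}+\mu|\nabla\Pi f|_{j,Z}\le C\min\{\mu^2|f|_{j,Z},\ \mu|f|_{j+1,Z}\}.
\]
If $(j+1)^s\ge\mu$, we use the first bound and $\mu^2\le d_j$. By~\eqref{m}, this covers the top order $j=m$. If $(j+1)^s<\mu$, we use the second bound and $\mu\theta_j=\mu\kappa_{j+1}\theta_{j+1}\le\frac4rd_{j+1}\theta_{j+1}$. This proves~\eqref{n3}.
\end{proof}

\section{A priori estimates for~\eqref{NLSb}}\label{sA}

In this section $\|z\|_{s,r}\le K$ and $v_0=\omega e^z$. Constants may depend on $N,\alpha,\lambda,n,r,K$, but not on $L,b,T,m$. We set
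\[
B=e^z+\sum_{l=1}^N\frac{(it)^l}{l!}\,\frac{\Delta^l\omega}\omega,\qquad \ell=\frac{\nabla\omega}\omega,
\]
and
\[
R=\omega^{-1}(i\Delta-\partial_t)(\omega B)=i\omega^{-1}\Delta\bigl(\omega(e^z-1)\bigr)+i\frac{(it)^N}{N!}\frac{\Delta^{N+1}\omega}\omega .
\]
We look for the solution in the form
\begin{equation}\label{ans}
v=\omega(B+A)e^{i\Phi},\qquad A(0)=0,\quad\Phi(0)=0,
\end{equation}
with $\Phi$ real. Let
\[
V=\frac{\nabla\Phi}\mu,\qquad H=\lambda\omega^\alpha|B+A|^\alpha+|V|^2 .
\]
We require that
\begin{equation}\label{ePhi}
\partial_t\Phi=-\mu^2\,\Pi H,\qquad\text{so that}\qquad \partial_tV=-\frac{\mu'}\mu V-\mu\nabla\Pi H .
\end{equation}
Then~\eqref{NLSb} is equivalent to
\begin{equation}\label{eA}
\partial_tA=i\omega^{-1}\Delta(\omega A)-2\mu V\cdot\nabla A+f,
\end{equation}
where
\[
f=R-2\mu V\cdot\bigl(\nabla B+(B+A)\ell\bigr)-\bigl(\mu\dv V+i\mu^2(1-\Pi)H\bigr)(B+A).
\]
We set
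\[
\cE(t)=\|A\|_{Z,t}+\|V\|_{Z,t},\qquad\cD(t)=[A]_{Z,t}+[V]_{Z,t}.
\]

\begin{prop}\label{pA}
There exist $\delta_0>0$, $L\ge1$ and $b_0\ge6L/\gamma$ with the following property. Let $b\ge b_0$, assume~\eqref{m}, and let $(A,\Phi)\in C([0,T_1],Z^m\times Z^{m+2})$, $T_1\le T$, solve~\eqref{ePhi}--\eqref{eA} with zero initial values. If $\cE\le\delta_0$ on $[0,T_1]$, then $\cE\le\frac{\delta_0}2$ on $[0,T_1]$.
\end{prop}

\begin{proof}
\Step1 The coefficients.\quad
The functions $e^{\pm z}-1$ and $e^{\alpha\Re z}-1$ are bounded in the algebra $G^s_r$. The function $\Delta^l\omega/\omega$ is a linear combination of powers $\jx^{-2p}$ with $p\ge l$, and $|D^\beta\jx^{-p}|\le C^{|\beta|+1}|\beta|!\,\jx^{-p}$ for $p>0$. Recall that $s>1$, $\theta_j\le(r/2)^j(j!)^{-s}$ and $d_j\le2\mu(j+1)^s$. The factor $2^{-j}$ absorbs any fixed number of additional derivatives. Therefore
\[
\|g\|_{Y,t}\le C,\qquad [g]_{Y,t}\le C\mu
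\]
for $g=B$, $\nabla B$, $e^{\pm z}$, $e^{\alpha\Re z}$, $\ell$ and $\Delta\omega/\omega$. The same bounds hold with $Z$ in place of $Y$ for $g=R$ and $g=\omega^\alpha$, since $n\alpha>N$. Moreover, $\|B-e^z\|_{Y,t}\le C/b$.

\Step2 The function $H$.\quad
We write
\begin{equation}\label{eta}
B+A=e^z(1+\eta),\qquad\eta=e^{-z}(B-e^z+A).
\end{equation}
By~\eqref{n1}, $\|\eta\|_{Y,t}\le C(b^{-1}+\|A\|_{Z,t})$, and there is $C_1$ such that
\[
\|\eta^p\|_{Y,t}\le(C_1\|\eta\|_{Y,t})^p,\qquad [\eta^p]_{Y,t}\le p\,(C_1\|\eta\|_{Y,t})^{p-1}[\eta]_{Y,t}.
\]
We fix $\delta_0\le1$ so small that $C_1\|\eta\|_{Y,t}\le\frac12$ and $\|\eta\|_{L^\infty}\le\frac12$ whenever $b\ge1/\delta_0$ and $\|A\|_{Z,t}\le2\delta_0$. Then $[\eta]_{Y,t}\le C(\mu+\cD)$. Expanding
\begin{equation}\label{bin}
|B+A|^\alpha=e^{\alpha\Re z}(1+\eta)^{\frac\alpha2}(1+\overline\eta)^{\frac\alpha2}
\end{equation}
in binomial series, we obtain
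\begin{equation}\label{bH}
\|H\|_{Z,t}\le C,\qquad[H]_{Z,t}\le C(\mu+\cD).
\end{equation}

\Step3 The source terms.\quad
Since $\mu$ is increasing, \eqref{ePhi} shows that $\widehat V(t)$ is supported in $\{|\xi|\le2\mu(t)\}$. Hence $V=\chi(D/2\mu)V$, and~\eqref{n3} gives $\mu\|\dv V\|_{Z,t}\le C\cD$. Together with~\eqref{n1}, \eqref{n3} and~\eqref{bH}, this yields
\begin{equation}\label{bf}
\|f\|_{Z,t}+\mu\|\nabla\Pi H\|_{Z,t}\le C(\mu+\cD).
\end{equation}
Next,
\[
\omega^{-1}\Delta(\omega A)=\Delta A+2\ell\cdot\nabla A+\omega^{-1}(\Delta\omega)A .
\]
So for $|\beta|\le m$, the function $D^\beta A$ solves~\eqref{eA} with $f$ replaced by
\[
f_\beta=D^\beta f+[D^\beta,(2i\ell-2\mu V)\cdot\nabla]A+i[D^\beta,\omega^{-1}\Delta\omega]A .
\]
By~\eqref{n1}, \eqref{n2} and~\eqref{bf},
\[
\sum_{j\le m}\theta_j\max_{|\beta|=j}\|f_\beta\|_Z\le C(\mu+\cD).
\]

\Step4 Conclusion.\quad
Lemma~\ref{lE} and~\eqref{ePhi} give, in the sense of distributions,
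\[
\frac d{dt}|A|_{j,Z}\le C\mu|A|_{j,Z}+\max_{|\beta|=j}\|f_\beta\|_Z,\qquad
\frac d{dt}|V|_{j,Z}\le\mu|\nabla\Pi H|_{j,Z}.
\]
We multiply by $\theta_j$, sum in $j$, and use~\eqref{w2} for $j\ge1$. This gives
\[
\frac{d\cE}{dt}\le-c_0L(\cD-\mu\cE)+C_2(\mu+\cD),
\]
with $C_2\ge1$ independent of $L$. We choose $L=C_2/c_0$, so that the terms in $\cD$ cancel. Then $\cE(t)\le2C_2\int_0^t\mu\le\frac{4C_2}{b\gamma}$. The result follows with
\[
b_0=\max\Bigl\{\frac{6L}\gamma,\ \frac1{\delta_0},\ \frac{8C_2}{\gamma\delta_0}\Bigr\}.\qedhere
\]
\end{proof}

\section{Global existence, asymptotics and proof of Theorem~\ref{T1}}\label{sG}

In this section, $f=O(\tau^p)$ means that $\|f(t)\|_{W^{l,\infty}}\le C_l\tau^p$ for every $l$.

\begin{prop}\label{pG}
Let $\|z\|_{s,r}\le K$ and $b\ge b_0$. The solution of~\eqref{NLSb} with $v_0=\omega e^z$ has the form $v=e^{a+i\phi}$ on $[0,\frac1b)$, with $a,\phi$ real and
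\begin{equation}\label{aphi}
a=\log\omega+O(1),\qquad\phi=O(\tau^{\gamma-1}).
\end{equation}
\end{prop}

\begin{proof}
Let $T<\frac1b$ and let $m$ satisfy~\eqref{m}. We write $v=\omega(B+\widetilde A)$, so that $A=(B+\widetilde A)e^{-i\Phi}-B$. The system~\eqref{ePhi}--\eqref{eA} becomes
\[
\partial_t\widetilde A=i\omega^{-1}\Delta(\omega\widetilde A)+R-i\lambda\mu^2\omega^\alpha|B+A|^\alpha(B+\widetilde A),\qquad\partial_t\Phi=-\mu^2\Pi H .
\]
It is semilinear in $(\widetilde A,\Phi)\in Z^m\times Z^{m+2}$. Indeed, $\omega^{-1}e^{it\Delta}\omega$ is a continuous group on $Z^m$, by Lemma~\ref{lE} and the density of Schwartz functions, and $\Pi$ maps $Z^m$ to $Z^{m+2}$. By~\eqref{bin}, the nonlinear terms are bounded and Lipschitz on bounded subsets of the region $\|A\|_{Z,t}\le2\delta_0$. The contraction principle gives a local solution.

As long as $\cE\le\delta_0$, estimate~\eqref{bH} shows that $\Phi$ is bounded in $Z^{m+2}$. Hence $\widetilde A$ is bounded in $Z^m$, and the solution can be continued. By Proposition~\ref{pA} and the continuity of $\cE$, the solution exists on $[0,T]$ and satisfies $\cE\le\delta_0$ there.

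By uniqueness, $v$ and $\Phi$ depend neither on $m$ nor on $T$, and both can be taken arbitrarily large. Since $\theta_j\ge(r/4)^j(j!)^{-s}$, we conclude from~\eqref{eta} and~\eqref{bH} that $\eta=O(1)$, $|\eta|\le\frac12$ and $H=O(1)$ on $[0,\frac1b)$. Integrating~\eqref{ePhi} gives $\Phi=O(\tau^{\gamma-1})$. The result follows, because $v=\omega\exp(z+\log(1+\eta)+i\Phi)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}]
Since $\|z\|_{s_*,r}\le\|z\|_{s,r}$ for $s\le s_*$, we may assume $s=s_*$ and apply Proposition~\ref{pG}. Let $\psi=\tau\phi$, so that $\psi=O(\tau^\gamma)$. In the variable $\tau$, equation~\eqref{NLSb} reads
\begin{align}
b\tau\,\partial_\tau a&=\Delta\psi+2\nabla a\cdot\nabla\psi,\label{ea}\\
b\tau^2\partial_\tau\phi&=|\nabla\psi|^2+\lambda\tau^\gamma e^{\alpha a}-\tau^2(\Delta a+|\nabla a|^2).\label{ephi}
\end{align}
By~\eqref{aphi} and~\eqref{ea}, there is $a_0$ such that $a=a_0+O(\tau^\gamma)$. Let $P=\lfloor1/\gamma\rfloor$, and fix $\epsilon>0$ so that $\delta=(P+1)\gamma-1-\epsilon$ is positive. We claim that for $1\le p\le P$,
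\begin{equation}\label{exp}
a=\sum_{0\le j<p}a_j\tau^{j\gamma}+O(\tau^{p\gamma-\epsilon}),\qquad
\psi=\sum_{1\le j<p}\psi_j\tau^{j\gamma}+O(\tau^{p\gamma-\epsilon}),
\end{equation}
where, for $j\ge1$, the functions $a_j,\psi_j$ are determined by $a_0$ and have bounded derivatives of all orders.

This is true for $p=1$. Assume it for some $p\le P$. We insert~\eqref{exp} in~\eqref{ephi} and use $\psi=O(\tau^\gamma)$ and $(p+1)\gamma\le2$. We obtain
\begin{equation}\label{exp2}
\partial_\tau\phi=-\sum_{j=1}^p\phi_j\tau^{j\gamma-2}+O(\tau^{(p+1)\gamma-2-\epsilon}).
\end{equation}
Here $-b\phi_j$ is the coefficient of $\tau^{j\gamma}$ in the expansion of $|\nabla\psi|^2+\lambda\tau^\gamma e^{\alpha a}$. It involves only $a_i,\psi_i$ with $i<j$, and $\phi_1=-\frac\lambda be^{\alpha a_0}$.

If $p<P$, then $(p+1)\gamma-\epsilon<1$. Integrating~\eqref{exp2} from $\tau=1$ gives the expansion of $\psi$ at order $p+1$, with $\psi_j=\phi_j/(1-j\gamma)$. Integrating~\eqref{ea} from $\tau=0$ then gives that of $a$, with
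\[
bj\gamma\,a_j=\Delta\psi_j+2\sum_{0\le i<j}\nabla a_i\cdot\nabla\psi_{j-i}.
\]
This proves the claim.

For $p=P$, the remainder in~\eqref{exp2} is $O(\tau^{\delta-1})$, which is integrable. Therefore there is $\phi_\infty$ such that
\[
\phi=\phi_\infty+\sum_{j=1}^P\phi_j\int_1^{1/\tau}\varsigma^{-j\gamma}\,d\varsigma+O(\tau^\delta).
\]
We let $W=e^{a_0+i\phi_\infty}$ and note that $\delta<\gamma$. At time $\frac t{1+bt}$ we have $1/\tau=1+bt$, so~\eqref{asy} follows from~\eqref{PC}.
\end{proof}

\section{Estimates for the linearized equation}\label{sL}

From now on $\lambda<0$. We fix $b>0$, an integer $k\ge2/\gamma$ and $0<\epsilon\le\frac12$. Constants may depend on these parameters, but not on $v_0\in\Reg_k$ or on $T$. Given $\vartheta>0$ and $T<\frac1b$, we write $\mu_T=\mu(T)$, $\tau_T=\tau(T)$, and we set
\begin{equation}\label{XT}
X_T(x)=-\frac{\chi(x)\sin(\vartheta\mu_Tx_1)}{\vartheta\mu_T}\,(1,0,\dots,0),\qquad e_T=-\dv X_T .
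\end{equation}

\begin{prop}\label{pL}
There exist $\vartheta,\delta,C>0$ and $t_0<T_0<\frac1b$, with $\tau(t_0)\le\frac1k$, such that the following holds. Let $v_0\in\Reg_k$ and $T_0\le T<\frac1b$, and let $w$ be the solution of~\eqref{LIN} with
\begin{equation}\label{wT}
w(T)=(1-i)\,e_T/\overline{v(T)} .
\end{equation}
Then
\begin{gather}
\|w(t_0)\|\ge\exp(\delta\mu_T^{1/s_*}),\label{big}\\
\|\nabla w(t_0)\|\le C\mu_T^{1+\epsilon}\|w(t_0)\|,\qquad\|\jx w(t_0)\|\le C\mu_T^3\|w(t_0)\| .\label{loc}
\end{gather}
\end{prop}

\begin{proof}
We work at times such that $\tau\le\frac1k$, and $T$ is taken as close to $\frac1b$ as needed. Let
\[
\nu=\frac{2\mu'}\mu=\frac{(2-\gamma)b}\tau,\qquad\sigma=\tau^{-1+\frac1k}.
\]
The function $\sigma$ is integrable, $\mu\le\sigma\le\mu^2$, and both $\sigma/\nu$ and $\sigma/\mu^2$ tend to $0$ as $t\to\frac1b$. Note also that $\mu^2\tau=\mu^{1/s_*}$.

\Step1 Hydrodynamic form of~\eqref{LIN}.\quad
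Set
\[
\rho=|v|^2,\qquad U=2\Im\frac{\nabla v}v,\qquad c=\alpha|\lambda|\mu^2|v|^\alpha,
\]
and let $D_t=\partial_t+U\cdot\nabla$ and $\cL f=-\rho^{-1}\dv(\rho\nabla f)$. We have $\partial_t\rho+\dv(\rho U)=0$, so that $\frac d{dt}\int\rho f=\int\rho D_tf$. By~\eqref{reg} and $n\alpha\ge1$,
\begin{equation}\label{coef}
\|U\|_{W^{1,\infty}}\le C\sigma,\quad\jx c\le C\mu^2,\quad|\nabla c|\le Cc,\quad D_tc=\Bigl(\nu-\frac\alpha2\dv U\Bigr)c .
\end{equation}
On $\{|x|\le2\}$ we also have $C^{-1}\le\rho\le C$, $|\nabla\rho|\le C$ and $c\ge\mu^2/C$.

For $t\le T$ the coefficients of~\eqref{LIN} are bounded in $W^{2,\infty}$, and $w(T)\in H^2$. So $w$ is continuous in time with values in $H^2$, and Lipschitz with values in $L^2$. The field $U$ has a bi-Lipschitz flow. This justifies the computations below.

We write $w=v\zeta$ and $\zeta=p+iq$ with $p,q$ real. Then~\eqref{LIN} becomes
\begin{equation}\label{pq}
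D_tp=\cL q,\qquad D_tq=-\cL p+cp,\qquad p(T)=-q(T)=\frac{e_T}{\rho(T)} .
\end{equation}
We define the displacement $X$ by
\begin{equation}\label{disp}
D_tX=(X\cdot\nabla)U+\nabla q,\qquad X(T)=\frac{X_T}{\rho(T)} .
\end{equation}
We claim that, at all times,
\begin{equation}\label{div}
\int\rho\,p\,\varphi=\int\rho\,X\cdot\nabla\varphi\qquad\text{whenever }\varphi,\nabla\varphi\in L^2(\rho\,dx).
\end{equation}
By density, it suffices to consider $\varphi$ Lipschitz and compactly supported. We extend it in time by $D_t\varphi=0$. Then $D_t(X\cdot\nabla\varphi)=\nabla q\cdot\nabla\varphi$, so both sides of~\eqref{div} have derivative $\int\rho\nabla q\cdot\nabla\varphi$. They agree at time $T$ by~\eqref{XT}, and the claim follows.

\Step2 Four identities.\quad
Set
\begin{gather*}
\cK=\int\rho|\nabla\zeta|^2,\qquad\cP=\int\rho\,cp^2,\qquad\cH=\cK-\cP,\qquad\cM=\int\rho|\zeta|^2=\|w\|^2,\\
\cG=\int\rho\,c|X|^2,\qquad\cI=\int\rho|X|^2,\qquad\cQ=\int\rho\,pq=\int\rho\,X\cdot\nabla q .
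\end{gather*}
In this section, $O(\sigma)$ denotes a function of $t$ bounded by $C\sigma$. We have
\begin{align}
\tfrac d{dt}\cH&=-\nu\cP+O(\sigma)(\cK+\cP),\label{i1}\\
\tfrac d{dt}(\cM-\cG)&=-\nu\cG+O(\sigma)(\cM+\cG),\label{i2}\\
\tfrac d{dt}\cI&=2\cQ+O(\sigma)\cI,\label{i3}\\
\tfrac d{dt}\cQ&=2\int\rho|\nabla q|^2-\cH .\label{i4}
\end{align}
Indeed, \eqref{i3} and~\eqref{i4} follow directly from~\eqref{disp} and~\eqref{pq}. For~\eqref{i1}, we use~\eqref{coef} and~\eqref{pq} to compute
\begin{align*}
\tfrac d{dt}\cK&=2\int\rho\,(\cL p\,D_tp+\cL q\,D_tq)+O(\sigma)\cK=2\int\rho\,cp\,\cL q+O(\sigma)\cK,\\
\tfrac d{dt}\cP&=2\int\rho\,cp\,\cL q+(\nu+O(\sigma))\cP .
\end{align*}
For~\eqref{i2}, we use~\eqref{div} with $\varphi=cq$:
\begin{align*}
\tfrac d{dt}\cM&=2\int\rho\,cpq=2\int\rho\,cX\cdot\nabla q+2\int\rho\,qX\cdot\nabla c,\\
\tfrac d{dt}\cG&=2\int\rho\,cX\cdot\nabla q+(\nu+O(\sigma))\cG .
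\end{align*}
By~\eqref{coef}, $|\int\rho\,qX\cdot\nabla c|\le C\mu\sqrt{\cM\cG}\le C\sigma(\cM+\cG)$, and~\eqref{i2} follows.

We need one more inequality. Let $\cH_+=\max\{\cH,0\}$. Taking $\varphi=cp$ in~\eqref{div} gives $\cP\le C\mu^2\sqrt{\cI(\cK+\cP)}$. Since $\cK\le\cP+\cH_+$, we deduce that
\begin{equation}\label{PI}
\cP\le C\mu^4\cI+\cH_+ .
\end{equation}

\Step3 The values at time $T$.\quad
When $\vartheta\mu_T$ is large, we have $\|e_T\|\approx1$, $\|\nabla e_T\|\le C\vartheta\mu_T$ and $\|X_T\|\approx(\vartheta\mu_T)^{-1}$. Hence $\cK(T)\le C\vartheta^2\mu_T^2$ and $\cP(T)\ge\mu_T^2/C$, with $C$ independent of $\vartheta$. We fix $\vartheta$ so small that $\cH(T)\le0$. Then
\[
-\cQ(T)=\tfrac12\cM(T)\approx1,\qquad\cI(T)\approx\mu_T^{-2},\qquad\cG(T)\le C .
\]
So the quotient $y=-\cQ/\cI$ satisfies $y(T)\ge2c_1\mu_T^2$ for some constant $c_1>0$.

\Step4 Exponential growth.\quad
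Let $T_1=T-c_2\tau_T/b$, where $0<c_2\le1$ will be chosen below. On $[T_1,T]$ we have $\mu\approx\mu_T$ and $\sigma\le C\nu\approx\tau_T^{-1}$. In this step, a prime denotes the derivative with respect to $T-t$.

By the Cauchy--Schwarz inequality, $\int\rho|\nabla q|^2\ge y^2\cI$. So~\eqref{i1} and \eqref{i3}--\eqref{PI} give
\[
\cI'=(2y+O(\sigma))\cI,\qquad y'\ge-\frac{\cH}{\cI}-C\sigma|y|,\qquad\cH'\le\frac C{\tau_T}(\mu_T^4\cI+\cH_+).
\]
Let $[T_2,T]$ be the largest subinterval of $[T_1,T]$ ending at $T$ on which $y\ge c_1\mu_T^2$. There we have $\cI'\ge c_1\mu_T^2\cI$, so that $\int_t^T\cI\le\cI(t)/(c_1\mu_T^2)$. Since $\cH(T)\le0$, Gronwall's inequality gives
\[
\cH_+(t)\le\frac{C\mu_T^4}{\tau_T}\int_t^T\cI\le\frac{C\mu_T^2}{\tau_T}\,\cI(t).
\]
It follows that $y'\ge-Cy/\tau_T$, and therefore $y\ge2c_1\mu_T^2e^{-Cc_2}$ on $[T_2,T]$. We fix $c_2$ so that $e^{-Cc_2}>\frac12$. Then $T_2=T_1$ by continuity. Consequently,
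\[
\cM\ge2|\cQ|=2y\cI\ge C^{-1}e^{c_1\mu_T^2(T-t)}\qquad\text{on }[T_1,T].
\]
Integrating over the first half of this interval, we obtain, for some $c_3>0$,
\begin{equation}\label{grow}
\int_{T_1}^T\nu\cM\,dt\ge C^{-1}\exp(c_3\mu_T^2\tau_T)=C^{-1}\exp(c_3\mu_T^{1/s_*}).
\end{equation}

\Step5 Proof of~\eqref{big}.\quad
By~\eqref{i2},
\[
\frac d{dt}\bigl[\mu^{-2\epsilon}(\cM-\cG)\bigr]=\mu^{-2\epsilon}\bigl[-\epsilon\nu\cM-(1-\epsilon)\nu\cG+O(\sigma)(\cM+\cG)\bigr].
\]
Since $\sigma/\nu\to0$, we can fix $t_0$, with $\tau(t_0)\le\frac1k$, such that the right-hand side is at most $-\frac\epsilon2\nu\mu^{-2\epsilon}\cM$ for $t\ge t_0$. Let
\[
S=\int_{t_0}^T\nu\cM\,dt .
\]
Integrating on $[t_0,T]$, we get $\frac\epsilon2S\le\mu_T^{2\epsilon}\cM(t_0)+\cG(T)$. For $T$ close to $\frac1b$, we have $T_1\ge t_0$ and $S$ is large by~\eqref{grow}, while $\cG(T)\le C$. Hence
\begin{equation}\label{S}
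S\le C\mu_T^{2\epsilon}\|w(t_0)\|^2 .
\end{equation}
Together with~\eqref{grow}, this proves~\eqref{big} with $\delta=c_3/3$.

\Step6 Proof of~\eqref{loc}.\quad
By~\eqref{i1}, $-\frac d{dt}\cH\le C\nu\cP+C\sigma\cH_+$ on $[t_0,T]$. Recall that $\cH(T)\le0$, that $\cP\le C\mu_T^2\cM$, and that $\sigma$ is integrable. Gronwall's inequality gives $\cH_+\le C\mu_T^2S$, and so $\cK\le C\mu_T^2(\cM+S)$. Since $\nabla w=v\nabla\zeta+w\nabla v/v$, we obtain
\begin{equation}\label{gradw}
\|\nabla w(t)\|\le C\mu_T\bigl(\|w(t)\|+\sqrt S\bigr)+C\sigma(t)\|w(t)\| .
\end{equation}
At $t=t_0$, this and~\eqref{S} give the first estimate in~\eqref{loc}.

Next, $\partial_t|w|^2=-2\dv\Im(\overline w\nabla w)+2\rho\,cpq$. Using $\jx c\le C\mu^2$ and~\eqref{gradw}, we deduce that
\[
\|\jx w(t_0)\|\le\|\jx w(T)\|+\int_{t_0}^T\bigl(2\|\nabla w\|+C\mu^2\|w\|\bigr)\le C+C\mu_T^2\sqrt S ,
\]
because $\int_{t_0}^T\|w\|^2\le CS$. The second estimate in~\eqref{loc} now follows from~\eqref{S} and~\eqref{big}.
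\end{proof}

\section{Proof of Theorem~\ref{T2}}\label{sT}

Let $s>s_*$, $r>0$ and $n'\ge0$. We fix $0<\epsilon\le\frac12$ such that
\begin{equation}\label{eps}
\frac{1+2\epsilon}s<\frac1{s_*},
\end{equation}
and we keep the notation of Section~\ref{sL}. We first convert Proposition~\ref{pL} into a statement at time $0$.

\begin{lem}\label{lT}
Let $v$ and $w$ be as in Proposition~\ref{pL}, with $T$ close enough to $\frac1b$. There exists $h\in G^s_r$ such that
\[
\Im\int\jx^{-n'}\,\overline h\,w(0)\ge C^{-1}\exp(\delta\mu_T^{1/s_*}),\qquad
\|h\|_{s,r}\le C\exp\bigl(C\mu_T^{(1+2\epsilon)/s}\bigr).
\]
\end{lem}

\begin{proof}
Let $f=w(0)$. Since $\|v_0\|=\|v(t_0)\|\le k\|\omega\|$, Proposition~\ref{pL2} applies on $[0,t_0]$ with uniform constants. In particular $\|f\|\approx\|w(t_0)\|$. For $y,\eta\in\R^N$, consider the Galilean transformation
\[
\Gamma g(t,x)=e^{i\eta\cdot x-i|\eta|^2t}g(t,x+y-2t\eta).
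\]
The function $\Gamma v$ solves~\eqref{NLSb}, and $\Gamma w$ solves the equation linearized at $\Gamma v$. At time $t_0$,
\[
\|\Gamma g-g\|\le C(|y|+|\eta|)\|\nabla g\|+C|\eta|\,\|\jx g\| .
\]
We apply this to $g=v$, using~\eqref{reg}, and to $g=w$, using~\eqref{loc}. Then~\eqref{L2b} gives
\begin{equation}\label{mod}
\|e^{i\eta\cdot x}f(\cdot+y)-f\|\le C\bigl(\mu_T^{1+\epsilon}|y|+\mu_T^3|\eta|+(|y|+|\eta|)^{\alpha_1}\bigr)\|f\| .
\end{equation}
Let $\Lambda=\mu_T^{1+2\epsilon}$ and $\varrho=\mu_T^4$, and set
\[
f_1=\|f\|^{-1}e^{-|x|^2/\varrho^2}\chi(D/\Lambda)f,\qquad h=-i\jx^{n'}f_1 .
\]
The function $\chi(D/\Lambda)f$ is an average of the translates $f(\cdot+y/\Lambda)$ against a fixed Schwartz function of $y$. Likewise, $e^{-|x|^2/\varrho^2}f$ is an average of the functions $e^{i\eta\cdot x/\varrho}f$ against a fixed Gaussian in $\eta$. By~\eqref{mod}, $\bigl\|f_1-f/\|f\|\bigr\|\le\frac12$ for $T$ close to $\frac1b$. Therefore
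\[
\Im\int\jx^{-n'}\overline hf=\Re\int\overline{f_1}f\ge\tfrac12\|f\| ,
\]
and the first estimate follows from~\eqref{big}.

Cauchy's estimates in a strip give
\[
|D^\beta(\jx^{n'}e^{-|x|^2/\varrho^2})|\le\varrho^{n'}C^{|\beta|+1}|\beta|! .
\]
Moreover, $\|D^\beta\chi(D/\Lambda)f\|\le(2\Lambda)^{|\beta|}\|f\|$. Since $s>1$, Leibniz's formula yields
\[
\|h\|_{s,r}\le C\varrho^{n'}\Lambda^N\sum_{j\ge0}\frac{(2r\Lambda)^j}{(j!)^s}\le C\varrho^{n'}\Lambda^N\exp\bigl(s(2r\Lambda)^{1/s}\bigr).
\]
This proves the second estimate.
\end{proof}

We use Ekeland's principle~\cite{Ek} in the following form. Let $F$ be a continuous function with $|F|\le M$ on a closed ball $\mathcal B$ of radius $\varrho_0$ in a Banach space. Then there is $h_*$ in the concentric ball of radius $\varrho_0/2$ such that $F(h)\ge F(h_*)-4M\varrho_0^{-1}\|h-h_*\|$ for all $h\in\mathcal B$.

\begin{proof}[Proof of Theorem~\ref{T2}]
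It suffices to show that for every $k\ge2/\gamma$ the set
\[
\mathcal S_k=\{h\in G^s_r;\ v_*+\jx^{-n'}h\in\Reg_k\}
\]
is closed and has empty interior.

\Step1 $\mathcal S_k$ is closed.\quad
Let $v_0^j\in\Reg_k$ converge to $v_0$ in $L^2$, and let $0<\tau\le\frac1k$. Then $v^j(t)\to v(t)$ in $L^2$. By~\eqref{reg}, suitable determinations of $\log v^j(t)$ are bounded in $W^{2,\infty}$ on every ball. So a subsequence converges locally in $C^1$, and the bounds~\eqref{reg} pass to the limit. Thus $\Reg_k$ is closed in $L^2$, and $\mathcal S_k$ is closed in $G^s_r$.

\Step2 A functional and its derivative.\quad
Suppose that $\mathcal S_k$ contains a closed ball $\mathcal B$ of radius $\varrho_0>0$. For $h\in\mathcal B$, let $v_h$ be the solution of~\eqref{NLSb} with initial value $v_*+\jx^{-n'}h$. For $T$ close to $\frac1b$, we set
\[
F_T(h)=\int X_T\cdot(\Re+\Im)\frac{\nabla v_h(T)}{v_h(T)}\,dx .
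\]
By~\eqref{reg} and~\eqref{XT}, $|F_T|\le C\mu_T$ on $\mathcal B$.

On $\{|x|\le2\}$, the functions $v_h(T)$ are equi-Lipschitz and bounded away from $0$. So if $h'\to h$ in $\mathcal B$, then $v_{h'}(T)/v_h(T)\to1$ uniformly on this set. For $h'$ close to $h$, an integration by parts gives
\[
F_T(h')-F_T(h)=\int e_T\,(\Re+\Im)\log\frac{v_{h'}(T)}{v_h(T)} .
\]
Hence $F_T$ is continuous. Let $h$ be interior to $\mathcal B$ and let $h_1\in G^s_r$. Let $w_1$ and $w$ solve the equation linearized at $v_h$, with $w_1(0)=\jx^{-n'}h_1$ and with $w(T)$ given by~\eqref{wT}. We use Proposition~\ref{pL2} and the bound $|\log(1+z)-z|\le|z|^2$ for $|z|\le\frac12$. They show that the derivative of $F_T$ at $h$ in the direction $h_1$ exists and equals
\begin{equation}\label{DF}
\int e_T\,(\Re+\Im)\frac{w_1(T)}{v_h(T)}=-\Im\int\overline{w_1(T)}\,w(T)=-\Im\int\jx^{-n'}\,\overline{h_1}\,w(0).
\end{equation}

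\Step3 Conclusion.\quad
By Ekeland's principle, there is an interior point $h_*$ of $\mathcal B$, depending on $T$, at which~\eqref{DF} is at most $C\varrho_0^{-1}\mu_T\|h_1\|_{s,r}$ in absolute value for every $h_1$. The initial value of $v_{h_*}$ belongs to $\Reg_k$, and the constants in Lemma~\ref{lT} are uniform on $\Reg_k$. Taking for $h_1$ the function given by that lemma, we obtain
\[
\exp(\delta\mu_T^{1/s_*})\le C\varrho_0^{-1}\mu_T\exp\bigl(C\mu_T^{(1+2\epsilon)/s}\bigr).
\]
As $T\to\frac1b$ we have $\mu_T\to\infty$, and this inequality contradicts~\eqref{eps}. Therefore $\mathcal S_k$ has empty interior.
\end{proof}

\end{document}
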